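\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Qvq}{Q^{\mathrm{vq}}}
\newcommand{\Qeq}{Q^{\mathrm{eq}}}
\newcommand{\Qent}{Q^{\mathrm{ent}}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Sharp constant for a three-dimensional quantization problem:\\
Gersho's conjecture fails for general norms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We solve the high-resolution quantization problem on $\R^3$ for the strictly convex norms $(|x|_\infty^2+\eta|x|_2^2)^{1/2}$, for every exponent $p>0$ and all small $\eta>0$. The constant in Zador's theorem is attained by the A15 crystal, which underlies the Weaire--Phelan foam, and every asymptotically optimal sequence of grids crystallizes into this structure.

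Its Voronoi cells have two different volumes. Hence Gersho's conjecture, that optimal cells may be taken congruent, is false for general norms in dimension three. Moreover the entropy-coded, fixed-rate and equal-weight quantization constants are three different numbers. The Euclidean case of the conjecture is not settled here.
\end{abstract}

\bigskip
\noindent{\em Keywords: quantization, Zador's Theorem, Gersho's conjecture, crystallization, cube tiling, Weaire--Phelan structure, dual quantization.}

\section{Introduction}

Let $\R^d$ be equipped with a norm $\norm{\cdot}$ and let $p>0$. To quantize a random vector $X$ is to replace it by a point of a finite grid $\Gamma$. In Voronoi quantization this point is the nearest one, and the best error at level $n$ is
\[
e_{n,p}(X)=\inf\big\{\norm{\dist(X,\Gamma)}_{L^p}:\ \Gamma\subset\R^d,\ |\Gamma|\le n\big\}.
\]
Its decay is described by the following result (see \cite[Theorem 6.2]{GL}).

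\begin{thm}[Zador]\label{thm:zador}
There is a constant $\Qvq=\Qvq_{\norm{\cdot},p,d}\in(0,\infty)$ such that, if $X$ has a moment of order larger than $p$ and $h$ is the density of the absolutely continuous part of its law, then
\[
\lim_{n\to\infty}n^{1/d}e_{n,p}(X)=\Qvq\,\norm{h}_{d/(d+p)}^{1/p}.
\]
\end{thm}

Pag\`es and Wilbertz \cite{PW} proved the same statement, again for every norm, for dual quantization, in which the grid point is random and has conditional mean $X$. Their constant is at least $\Qvq$. Neither theorem gives the value of its constant or the shape of the optimal grids. Both matters come up in the closing questions of \cite{PW}, which ask to compare the two constants and to evaluate the dual error of an optimal Voronoi grid.

Little is known on these points even for Voronoi quantization. If the unit ball tiles $\R^d$ by translations, as for $|\cdot|_\infty$, an optimal cell is a ball and $\Qvq$ is elementary \cite[Section 8]{GL}. In the Euclidean plane the optimal cell is the regular hexagon \cite{FT,Gr}. To our knowledge, the tiling balls are the only cases with $d\ge3$ in which $\Qvq$ has been determined.

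The accepted picture is Gersho's conjecture \cite{Ge}: {\em the constant $\Qvq$ is attained by a tessellation into congruent cells}. Gersho formulated it for the Euclidean norm. It makes sense for every norm, which is the generality in which space-filling cells are studied in \cite[Section 8]{GL}. It implies that, for the uniform distribution, nothing is gained by entropy coding (see \cite{GN}) and nothing is lost by imposing equal weights (compare \cite[Conjecture 1.2]{Qu}).

In Euclidean $3$-space the candidate is the body-centered cubic lattice. It is optimal among lattices, by \cite{BS} for $p=2$ and by the recent preprints \cite{BCR,Luo} for other exponents. It is stable under small periodic perturbations \cite{AI,LX}, and the complexity of optimal cells is bounded \cite{CL}. The Weaire--Phelan structure, which disproved Kelvin's conjecture on foams \cite{WP}, was tested as a Euclidean quantizer in \cite{KN} and found slightly worse.

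The aim of this paper is to solve the three-dimensional problem, among all grids, for a family of strictly convex norms. For these norms the Weaire--Phelan arrangement is the optimum, and Gersho's conjecture fails together with both consequences above. The main result is Theorem~\ref{thm:main}. Its proof has three steps.

\smallskip
-- Near the norm $|\cdot|_\infty$, good grids are close to tilings by cubes. We compute the leading cost of such a tiling and show that it has a single minimizer (Section~\ref{sec:cell}).

\smallskip
-- We expand the exact cost around this minimizer, with remainders that are uniform in the norm (Lemma~\ref{lem:local}).

\smallskip
-- We show that the linear terms of the expansion telescope (Lemma~\ref{lem:linear}). This turns the asymptotic statement into an exact inequality.

\smallskip
The division of the points into regular ones and defects is familiar from crystallization proofs for particle systems \cite{Th,FlT}. Apart from Theorem~\ref{thm:zador}, the paper is self-contained.

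\smallskip
\noindent{\sc Notations:} $\bullet$ $|x|=|x|_2$ is the Euclidean norm, $e_1,e_2,e_3$ is the canonical basis, and $K_a=a+[-1,1]^3$. Unless written with $\dist$, distances are Euclidean.

\noindent$\bullet$ From now on $\norm{x}=(|x|_\infty^2+\eta|x|^2)^{1/2}$ on $\R^3$. The function $\dist$ and the Voronoi cells $V_a$, $a\in\Gamma$, refer to this norm. The cells overlap in null sets only.

\noindent$\bullet$ $U$ is uniformly distributed on $[0,1]^3$. For a periodic set, sums and cardinalities are taken over one period.

\noindent$\bullet$ The constants $c,C>0$, and those implied by $O(\cdot)$, may depend on $p$ but not on $\eta$.

\section{Main results and motivation}

\subsection{Main results}

The A15 crystal is the set
\[
\A=4\Z^3+\big\{(0,0,0),\ (2,2,2),\ (\pm1,0,2),\ (2,\pm1,0),\ (0,2,\pm1)\big\}.
\]
It has density $1/8$. The sites of the first two classes are called {\em isolated}. The others are {\em column sites}: they form {\em columns} such as $(2\Z+1)\times\{0\}\times\{2\}$, with axis $e_1$, $e_2$ or $e_3$. Put
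\[
D=\frac1{64}\int_{[0,4]^3}\dist(x,\A)^p\,dx .
\]
A set $\Gamma$ is {\em $(R,\varepsilon)$-crystalline at} $a\in\Gamma$ if there are a translate $\A'\ni a$ of $\A$ and vectors $u_b$, $b\in\A'$, with $u_a=0$ and $|u_b|\le\varepsilon$, such that $\Gamma$ coincides with $\{b+u_b:b\in\A'\}$ within distance $R$ of $a$. When $R\ge10$ and $\varepsilon\le1/10$ the translate is unique, so $a$ is of isolated or of column type.

We need two relatives of $\Qvq$. Consider Borel partitions $A_1,\dots,A_n$ of $[0,1]^3$ with points $x_1,\dots,x_n$, and let $\widehat U=x_i$ on $\{U\in A_i\}$. Let $H=-\sum_i\vol(A_i)\log\vol(A_i)$ be the entropy.
\begin{itemize}
\item $\Qeq$ is the infimum of $\liminf n^{1/3}\norm{U-\widehat U}_{L^p}$ over all sequences of such partitions with $n\to\infty$ and $\sum_i|\vol(A_i)-1/n|\to0$.
\item $\Qent$ is the infimum of $\liminf e^{H/3}\norm{U-\widehat U}_{L^p}$ over all sequences with $H\to\infty$.
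\end{itemize}
Clearly $\Qent\le\Qvq\le\Qeq$. A tessellation into congruent bounded cells, restricted to large cubes and rescaled, is a competitor for $\Qeq$. This holds for any notion of congruence that preserves volume. So Gersho's conjecture implies $\Qvq=\Qeq$.

\begin{thm}\label{thm:main}
For every $p>0$ there is $\eta_0>0$ such that the following holds for $0<\eta<\eta_0$.

\noindent$(a)$ The A15 crystal is optimal: $\Qvq_{\norm{\cdot},p,3}=\frac12D^{1/p}$.

\noindent$(b)$ Let $\Gamma_n\subset[0,1]^3$ satisfy $|\Gamma_n|\le n$ and $n^{1/3}\norm{\dist(U,\Gamma_n)}_{L^p}\to\Qvq$, along some sequence $n\to\infty$. Then $|\Gamma_n|=n-o(n)$. For all $R,\varepsilon>0$, the set $2n^{1/3}\Gamma_n$ is $(R,\varepsilon)$-crystalline at all but $o(n)$ of its points, and $n/4+o(n)$ of these are of isolated type.

\noindent$(c)$ $\Qent<\Qvq<\Qeq$. In particular Gersho's conjecture is false for $\norm{\cdot}$.
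\end{thm}

The three constants depend continuously on the norm. Hence the strict inequalities in $(c)$ hold on an open set of norms, which contains smooth ones. They come from the following computation, carried out in the appendix.

\begin{prop}[Two volumes]\label{prop:vol}
The Voronoi cells of $\A$ have volume $8-\eta^2/4+O(\eta^3)$ at isolated sites and $8+\eta^2/12+O(\eta^3)$ at column sites.
\end{prop}

\subsection{Why two kinds of cells?}

When $\eta=0$ every tiling by cubes is optimal. When $\eta>0$ the faces of the unit ball bulge slightly, and two neighbours fit best when the bulge of one faces the edge of the other. In the plane this selects the brick wall, in which each row is shifted by half a brick.

In space one would like all sections, in the three directions at once, to be brick walls. A tiling made of layers cannot achieve this. Exactly one tiling does: it consists of three interlaced families of columns, with single cubes in the remaining holes. Its centres form $\A$.

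\section{Cube tilings and cell energy: background and basic properties}

\subsection{Cube tilings}

A {\em cube tiling} is a set of centres $a$ such that the cubes $K_a$ tile $\R^3$. A {\em contact} is an intersection $f=K_a\cap K_b$ of positive area. It is a rectangle, normal to some $e_i$ with $|a_i-b_i|=2$. Almost every section parallel to a coordinate plane is a tiling by translates of a square, and such a tiling consists of parallel rows. We call it a {\em brick wall} if each row is shifted by $1$ with respect to the next.

The set $\A$ is a cube tiling. It arises from the standard tiling $2\Z^3$ by sliding three disjoint families of columns, and is the classical example of a tiling without layers (see \cite{DIP}). Its sections at non-integer levels are brick walls. The following properties are checked on one period.

\smallskip
\noindent(P1) $\A$ is invariant under $4\Z^3$, the cyclic permutations of the coordinates, the reflections in the planes $x_i\in2\Z$, and the map $x\mapsto(2-x_1,x_3-2,x_2+2)$. The last map fixes the site $(1,0,2)$ and reverses its column. These maps are isometries of $\norm{\cdot}$. They generate a group, the {\em symmetries} of $\A$, which is transitive on isolated sites and on column sites.

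\smallskip
\noindent(P2) The site $0$ is in contact with the twelve column sites obtained from $(\pm2,\pm1,0)$ by cyclic permutations. Each column site is in contact with four isolated sites, and is their barycentre.

\smallskip
\noindent(P3) Call two sites {\em $i$-linked} if they are joined by a chain of contacts normal to $e_i$. Each column with axis $e_i$ is a class for this relation, and its contacts normal to $e_i$ lie in planes $x_i\in2\Z$. All the other sites form one class, whose contacts normal to $e_i$ lie in planes $x_i\in2\Z+1$.

\begin{lemma}[Brick walls]\label{lem:brick}
If almost all sections of a cube tiling, in the three coordinate directions, are brick walls, then the tiling is a translate of $\A$.
\end{lemma}

\begin{proof}
Centres of cubes in contact differ by integer vectors, so we may assume that all centres lie in $\Z^3$. For $x$ with non-integer coordinates, let $\pi_i(x)\in\{0,1\}$ be the parity of the $i$-th coordinate of the centre of the cube containing $x$. It does not depend on $x_i$. In a section parallel to $e_i$ and $e_j$ whose rows run along $e_i$,
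\begin{equation}\label{eq:wall}
\pi_j\text{ is constant, and }\pi_i\text{ jumps exactly where }x_j\in\pi_j+1+2\Z .
\end{equation}

First, no $\pi_k$ is constant on $\R^3$. Suppose $\pi_3$ were. Then all vertical sections have horizontal rows, so both $\pi_1$ and $\pi_2$ change across a plane of horizontal faces. In the horizontal sections on the two sides of that plane, one of these functions has the same jumps while the other takes two different constant values. This contradicts \eqref{eq:wall}.

Next, both row directions occur among the sections normal to a given axis. Suppose, say, that all sections normal to $e_3$ have rows along $e_1$. Then $\pi_2$ is a non-constant function of $x_3$ alone, so all sections normal to $e_1$ have rows along $e_2$. By \eqref{eq:wall} the jumps of $\pi_2$ determine $\pi_3$, which is then constant. This has just been excluded.

Thus $\pi_1(x_2,x_3)$ is constant on some lines of each of the two directions. These lines cross, so all the constants agree. The same holds for $\pi_2$ and $\pi_3$, and after a translation the constants are $0$. Put $I=[-1,1]+4\Z$. By \eqref{eq:wall}, on an axis-parallel line each $\pi_i$ is now zero, or the indicator of $I$ or of $I^c$.

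Let $S_3$ be the set of levels $x_3$ whose section has rows along $e_1$, and define $S_1,S_2$ by cyclic permutation. Then $\pi_1$ vanishes for $x_3\notin S_3$, and $\pi_2$ vanishes for $x_3\in S_3$. Each of them is non-constant on some line parallel to $e_3$. So each of $S_3$ and $S_3^c$ contains $I$ or $I^c$, that is, $S_3\in\{I,I^c\}$. After a translation in $2\Z^3$ we have $S_1=S_2=S_3=I^c$. Then $\pi_1=1$ exactly when $x_2\in I$ and $x_3\in I^c$, and cyclically for $\pi_2,\pi_3$. These are the parities of $\A$, and they determine the tiling.
\end{proof}

\subsection{The cell energy}

Set
\[
\lambda=\Big(1+\frac p3\Big)D,\qquad r=\lambda^{1/p},\qquad \beta=\int_{\R^3}(\lambda-\norm{x}^p)_+\,dx .
\]
The Voronoi cells of $\A$ differ from the cubes only in a layer of thickness $O(\eta)$, where the competing distances differ by $O(\eta)$. Hence $D=\frac18\int_{K_0}\norm{x}^pdx+O(\eta^2)$. By homogeneity, $\lambda$ is the mean of $\norm{x}^p$ over $\partial K_0$, up to $O(\eta^2)$. The mean of $|x|^2$ there is $5/3$, so
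\begin{equation}\label{eq:r}
r=1+\tfrac56\eta+O(\eta^2).
\end{equation}

For a locally finite set $\Gamma$ and $a\in\Gamma$, we compare the cell $V_a$ with the ball $B_a=\{x:\norm{x-a}\le r\}$, as in the classical ball lower bound for $\Qvq$. The {\em energy} of $a$ is
\[
W_a=\int_{V_a\triangle B_a}\big|\norm{x-a}^p-\lambda\big|\,dx=\int_{V_a}\big(\norm{x-a}^p-\lambda\big)dx+\beta\ \ge0 .
\]
Its mean over the sites of $\A$ is $w=8(D-\lambda)+\beta$. If $\Gamma$ is $L\Z^3$-periodic, then
\begin{equation}\label{eq:sum}
\sum_{a\in\Gamma}(W_a-w)=\int_{[0,L]^3}\dist(x,\Gamma)^pdx-DL^3-(\lambda-D)\big(L^3-8|\Gamma|\big).
\end{equation}
Our goal is to show that the left side is non-negative. The choice of $\lambda$ ensures that the mean energy of $(1+t)\A$, namely
\begin{equation}\label{eq:dil}
8D(1+t)^{3+p}-8\lambda(1+t)^3+\beta,
\end{equation}
has derivative $0$ at $t=0$.

\subsection{Strain variables}\label{sec:strain}

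Let $u=(u_b)_{b\in\A}$ be a displacement of the sites, with coordinates $u_b^i$. For a contact $f=K_a\cap K_b$ with $b_i-a_i=2$, and for a column site $b$ with axis $e_i$, put
\[
g_f=\frac{u^i_b-u^i_a}{\eta},\qquad \theta_b=u_b^i-\frac14\sum_a u_a^i .
\]
The last sum runs over the four isolated sites in contact with $b$. We set $\theta_b=0$ at isolated sites. These are the {\em strain variables}. They do not change when a constant is added to $u$.

Fix a site $a$. By (P3), on the sites within distance $10$ of $a$ we can write
\begin{equation}\label{eq:zeta}
u=\text{constant}+\vartheta+\eta v .
\end{equation}
Here $\vartheta$ fixes the isolated sites and slides each column rigidly along its axis, the column of $a$ (if any) by $\theta_a$. The pair $\zeta=(\vartheta,v)$ is a linear function, with coefficients independent of $\eta$, of the strain variables within some absolute distance $R_1\ge 20$ of $a$. Let $z_a$ be the largest modulus of these variables, so that $|\zeta|\le Cz_a$, and let
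\[
s_a^2=\theta_a^2+\sum_{f\subset K_a}g_f^2 .
\]
A point $a$ of an arbitrary set $\Gamma$ is {\em $\rho$-regular} if $\Gamma$ is $(2R_1,\rho)$-crystalline at $a$ and the corresponding displacement has $z_a\le\rho$. For small $\rho$, the labellings attached to nearby regular points agree up to a translation. Types, contacts and strain variables are therefore well defined around regular points.

\section{One-cell lemma and applications}\label{sec:cell}

Consider a cube tiling with a real number $g_f$ attached to each contact. For a contact $f$ with side lengths $s,t\in(0,2]$, and for a centre $a$, define
\begin{gather*}
M_f=st\Big[\Big(2g_f+\tfrac23(s-1)(s-2)+\tfrac23(t-1)(t-2)\Big)^2+\frac{s^4+t^4}{45}\Big],\\
M_a=\frac p{32}\sum_{f\subset K_a}M_f .
\end{gather*}
We shall see that $\eta^2M_a$ is the leading part of $W_a$. Put $w_0=17p/60$.

\begin{lemma}[One cell]\label{lem:cell}
$(a)$ One always has $M_a\ge w_0$. If equality holds for all $a$, then the tiling is a translate of $\A$ and all $g_f$ vanish.

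\noindent$(b)$ If the tiling is obtained from $\A$ by sliding each column by at most $1/2$, then $M_a\ge w_0+c\big(|\vartheta_a|^2+\sum_{f\subset K_a}g_f^2\big)$, where $\vartheta_a$ is the slide of $a$. Moreover $M_a=w_0$ when all slides and all $g_f$ vanish.
\end{lemma}

\begin{proof}
Cut $K_a$ by a plane parallel to a coordinate plane. The contacts divide the boundary of the square section into segments. Integrate the sum of the fifth powers of their lengths over the level of the plane, and add over the three directions. The result is $\sum_{f\subset K_a}st(s^4+t^4)$.

The square belongs to a row, so two opposite sides are undivided and contribute $2\cdot2^5$. Each of the other two sides contributes
\[
s^5+(2-s)^5\ge2+20(s-1)^2
\]
for some $s\in(0,2]$. Hence $\sum st(s^4+t^4)\ge3\cdot2\cdot68=408$, and $\frac p{32}\cdot\frac{408}{45}=w_0$.

If equality holds for all $a$, almost all sections are brick walls and Lemma~\ref{lem:brick} applies. All side lengths are then $1$ or $2$, so the squared term in $M_f$ is $4g_f^2$. This proves $(a)$.

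In $(b)$, contact sides of length $2$ keep their length, and those of length $1$ stay in $[\frac12,\frac32]$. The inequality above bounds their squared deviations from $1$ by $C(M_a-w_0)$. These deviations include $|\vartheta_a|$. The squared term in $M_f$ then bounds $g_f^2$.
\end{proof}

\begin{prop}\label{prop:compact}
Let $\Gamma$ be locally finite and $a\in\Gamma$. The numbers $R$ below do not depend on $\Gamma$ or $a$.

\noindent$(a)$ If $\eta$ is small, the points $b\in\Gamma$ with $W_b\le\eta$ are at mutual distances at least $1$.

\noindent$(b)$ For every $\varepsilon>0$ there is $R$ such that, if $\eta<1/R$ and $W_b\le\eta$ for all $b$ within distance $R$ of $a$, then $W_a\ge(w_0-\varepsilon)\eta^2$.

\noindent$(c)$ For every $\rho>0$ there is $R$ such that, if $\eta<1/R$ and $W_b\le(w_0+1/R)\eta^2$ for all $b$ within distance $R$ of $a$, then $a$ is $\rho$-regular.
\end{prop}

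\begin{proof}
{\sc Step 1.} Outside any fixed neighbourhood of $\partial K_b$, the function $|\norm{x-b}^p-\lambda|$ is bounded below for small $\eta$. So $\vol(V_b\triangle K_b)\to0$ when $\eta$ and $W_b$ tend to $0$. Since the cells have disjoint interiors, $(a)$ follows.

If $(b)$ or $(c)$ fails, there are counterexamples with $a=0$, $R\to\infty$ and $\eta\to0$. Along a subsequence they converge locally to a set of centres of non-overlapping cubes. These cubes cover $\R^3$. Indeed, since $0\in\Gamma$, a fixed ball is covered by the cells of boundedly many points at bounded distance, and each of these cells is close to its cube. So the limit is a cube tiling.

\smallskip
{\sc Step 2.} Let $f$ be a contact of the limit, normal to $e_i$. Let $a,b$ now denote the points of $\Gamma$ which converge to the centres of its two cubes, with $b_i>a_i$, and write $b_i-a_i=2+\eta g$. Thus $\eta g\to0$. Write $x=(x_i,x')$, and keep $x'$ in a compact subset of the relative interior of $f$. Near the contact only $a$ and $b$ compete, and
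\[
\norm{x-a}^2=(1+\eta)(x_i-a_i)^2+\eta|x'-a'|^2,
\]
with the same formula for $b$. On the line above $x'$, the common value $\varrho$ of the two distances at the cell boundary solves
\[
\sqrt{\varrho^2-\eta|x'-a'|^2}+\sqrt{\varrho^2-\eta|x'-b'|^2}=\sqrt{1+\eta}\,(2+\eta g).
\]
With \eqref{eq:r} this gives, uniformly in $x'$,
\[
\varrho-r=\frac\eta4\big(m(x')+o(1)\big),\qquad m(x')=2g+|x'-a'|^2+|x'-b'|^2-\frac43 .
\]
On this line $V_a\triangle B_a$ contains the segment on which $\norm{x-a}$ lies between $r$ and $\varrho$. It contributes $(1+o(1))\frac p2(\varrho-r)^2$ to $W_a$.

In the limit, a side of $f$ of length $s$ corresponds to an offset $2-s$ of the centres. If $y$ is the coordinate along this side, measured from its midpoint, the corresponding part of $|x'-a'|^2+|x'-b'|^2$ is $2y^2+(2-s)^2/2$. It has mean $\frac23+\frac23(s-1)(s-2)$ and variance $s^4/45$. Therefore $\int_fm^2=M_f$, with $g_f=g$.

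\smallskip
{\sc Step 3.} Pass to a subsequence along which each $g$ has a limit $g_f\in[-\infty,\infty]$. By Step 2, $\liminf\eta^{-2}W_a\ge M_a$ for every centre of the limit, with $M_a=\infty$ if one of its $g_f$ is infinite. Lemma~\ref{lem:cell}$(a)$ now contradicts the failure of $(b)$. Under the hypothesis of $(c)$ it shows that the limit is a translate of $\A$ and that all $g_f$ vanish. So $0$ is eventually $\rho$-regular, again a contradiction.
\end{proof}

\section{Proof of the sharp constant theorem}

Proposition~\ref{prop:compact} determines the optimal energy up to $o(\eta^2)$ per point. To obtain its exact value we study displacements of $\A$ with $z_a\le\rho$, where $\rho$ is a small constant. We keep the labels $b\in\A$ for the displaced points $b+u_b$.

We first redistribute the energy, in coordinates which follow the sliding columns. Put
\[
y_{b,i}(x)=\big((x-b-u_b)_i^2+\eta|x-b-u_b|^2\big)^{p/2}-\lambda,\qquad y_b=\max_iy_{b,i}.
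\]
Then $y_b=\norm{x-b-u_b}^p-\lambda$ and $W_b=\int\ell_b$, where $\ell_b=y_b\mathbf 1_{V_b}+(y_b)_-$. The total density is
\begin{equation}\label{eq:ell}
\ell=\sum_b\ell_b=\min_by_b+\sum_b(y_b)_- .
\end{equation}

By (P3), contacts normal to $e_i$ which belong to different $i$-classes are at distance at least $1$. So for each $i$ there is a smooth partition of unity $(\psi_b^i)_{b\in\A}$, with $\psi^i_b$ supported within distance $4$ of $b$, having the following property. Within $|\cdot|_\infty$-distance $1/4$ of a contact normal to $e_i$, only sites of the $i$-class of that contact have $\psi^i_b\neq0$. By averaging we make this choice compatible with the symmetries of $\A$. Define
\[
T(x)=x+\sum_{i,b}\psi_b^i(x)\,u_b^i\,e_i .
\]
For small $\rho$ this is a diffeomorphism near $K_a$. With $\zeta$ as in \eqref{eq:zeta}, if $x$ is within $|\cdot|_\infty$-distance $1/4$ of a face of $K_b$ normal to $e_i$, then
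\begin{equation}\label{eq:key}
(Tx-b-u_b)_i=(x-b)_i+\eta\cdot(\text{a linear form in }\zeta,\text{ smooth in }x).
\end{equation}
Consequently $y_b(Tx)=|x-b|_\infty^p-1+O(\eta)$ near $\partial K_b$. We fix a large constant $\kappa$. Then $\ell\circ T$ vanishes outside the $\kappa\eta$-neighbourhood, for $|\cdot|_\infty$, of the boundaries of the cubes, and it is $O(\eta)$ inside.

Let $\chi_a$ be the indicator of $\{|x-a|_\infty\le1+\kappa\eta\}$ divided by the sum of these indicators over all sites. It does not depend on $u$. The redistributed energy is
\[
E_a(u)=\int\chi_a\,(\ell\circ T)\,\det T'\,dx .
\]
It is invariant under adding a constant to $u$, and compatible with the symmetries.

\begin{lemma}[Local expansion]\label{lem:local}
There is $\rho>0$ such that the following holds for small $\eta$, whenever $z_a\le\rho$.

\noindent$(a)$ $W_a-E_a=\sum_{|b-a|\le4}X_{ab}$, where $X_{ab}=-X_{ba}=O(\eta^3)$.

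\noindent$(b)$ $E_a(0)=w_0\eta^2+O(\eta^3)$. The function $E_a$ has a differential $L_a$ at $u=0$, which is a combination of the strain variables within distance $R_1$ of $a$ with coefficients $O(\eta^3)$, and
\[
E_a(u)\ge E_a(0)+L_a(u)+c\eta^2s_a^2-C\eta^3z_a^2 .
\]
\end{lemma}

\begin{proof}
The identity in $(a)$ holds with $X_{ab}=\int[\chi_b\,(\ell_a\circ T)-\chi_a\,(\ell_b\circ T)]\det T'$. For a contact $f$, let $\Omega_f$ be the set of points within $\kappa\eta$ of its plane whose projection lies in $f$, at distance more than $2\kappa\eta$ from the relative boundary. The rest of the support of the integrands lies in a fixed set $\Omega'$. This set is contained in boundedly many tubes of radius $O(\eta)$ around unit edges of the lattice $\Z^3$, so $\vol(\Omega')=O(\eta^2)$.

\smallskip
{\sc Step 1} ({\em Contacts}). Let $f=K_a\cap K_b$, and say $b_i-a_i=2$. On $\Omega_f$ we have $\chi_a=\chi_b=1/2$, and only $y_{a,i}$ and $y_{b,i}$ enter \eqref{eq:ell}. Write $x_i=a_i+1+\eta\tau$, and put
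\[
Y_a=\eta^{-1}y_{a,i}\circ T,\qquad Y_b=\eta^{-1}y_{b,i}\circ T .
\]
By \eqref{eq:key} these are smooth functions of $(x',\tau,\zeta,\eta)$, down to $\eta=0$, and of the parameter $(\lambda-1)/\eta=5p/6+O(\eta)$. At $\eta=0$ they are affine in $\tau$, with slopes $p$ and $-p$. So the zeros $\tau_a,\tau_b,\tau_*$ of $Y_a$, $Y_b$ and $Y_a-Y_b$ are smooth as well. The integrals of $(\ell_a\circ T)\det T'$ and $(\ell_b\circ T)\det T'$ along the normal line are
\[
\eta^2\int_{\tau_a}^{\tau_*}Y_a\det T'\,d\tau\qquad\text{and}\qquad\eta^2\int_{\tau_*}^{\tau_b}Y_b\det T'\,d\tau .
\]
After division by $\eta^2$, both are smooth, and they agree at $\eta=0$. Since $\Omega'$ contributes $O(\eta^3)$, this proves $(a)$.

At $\eta=0$, the map $T$ sends $f$ onto the corresponding contact of the slid tiling $\A+\vartheta$. Step 2 of the proof of Proposition~\ref{prop:compact} identifies the limit of either integral over $\Omega_f$, divided by $\eta^2$, as $\frac p{32}M_f$. So the sets $\Omega_f$ contribute
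\begin{equation}\label{eq:main}
\eta^2\big(M_a(\zeta)+O(\eta)\big)
\end{equation}
to $E_a$, where the remainder is $O(\eta)$ in the $C^2$ norm with respect to $\zeta$.

\smallskip
{\sc Step 2} ({\em Edges}). We claim that the contribution of $\Omega'$ is an affine function of $\zeta$ with coefficients $O(\eta^3)$, up to an error $O(\eta^3|\zeta|^2)$.

Fix $x\in\Omega'$. By \eqref{eq:ell}, $\ell(Tx)$ is a continuous piecewise linear function of those $y_{b,i}(Tx)$ for which $x$ is within $O(\eta)$ of a face of $K_b$ normal to $e_i$. The other $y_{b,i}$ play no role when $z_a\le\rho$. By \eqref{eq:key}, the relevant ones are $O(\eta)$, together with their first two derivatives in $\zeta$. For almost every $x$ they are distinct and non-zero at $\zeta=0$, so the integrand is differentiable there.

Follow the segment from $0$ to $\zeta$. If the same linear piece applies throughout, the first order Taylor remainder of the integrand is $O(\eta|\zeta|^2)$. Otherwise we say that $x$ {\em switches}, and the remainder is $O(\eta|\zeta|)$. It suffices to prove that
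\begin{equation}\label{eq:switch}
\vol\{x\in\Omega':x\text{ switches}\}=O(\eta^2|\zeta|).
\end{equation}
At a switch one of the following relations holds:
\[
y_{b,i}=0;\qquad y_{b,i}=y_{b,j}\ \ (i\ne j);\qquad y_{b,i}=y_b=y_{b',j}=y_{b'}=\min_{b''}y_{b''}\ \ (b\ne b').
\]
The same relation then holds at $\zeta=0$, up to $O(\eta|\zeta|)$. At $\zeta=0$ the gradient of $y_{b,i}$ is $p\nu+O(\eta)$, where $\nu=\pm e_i$ is the outer normal of the face concerned.

In the first relation, and whenever the two normals differ, the coordinate $x_i$ is thus confined to an interval of length $O(\eta|\zeta|)$ once the others are given. Inside a tube this leaves a volume $O(\eta^2|\zeta|)$.

There remains the third relation with equal normals, so that $j=i$ and $b_i=b'_i$. It gives
\begin{equation}\label{eq:slab}
|x-b|^2-|x-b'|^2=O(|\zeta|),
\end{equation}
which is a slab of thickness $O(|\zeta|)$ normal to $b-b'$. Its part within $O(\eta)$ of a point of $\Z^3$ has volume $O(\eta^2|\zeta|)$. So we may assume that $x$ lies in a tube of direction $e_k$, at distance at least $C\eta$ from its ends. Then $k\neq i$. If $b_k\ne b'_k$, the slab is transversal to the tube and the volume is again $O(\eta^2|\zeta|)$.

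Finally let $b_k=b'_k$, and let $m$ be the third index. Then $b-b'=\pm2e_m$, and the tube surrounds an edge of the common face of $K_b$ and $K_{b'}$. The section normal to $e_k$ is a brick wall. So a third cube $K_o$ lies across the two faces normal to $e_i$, and $x_m=o_m+O(\eta)$.

The inequalities $y_{b,i}\ge y_{b,m}$ and $y_{b',i}\ge y_{b',m}$ at the switch give $|x_i-b_i|\ge1-O(\eta|\zeta|)$. Hence $|x_i-o_i|\le|x_i-b_i|+O(\eta|\zeta|)$. The inequality $y_o\ge y_b$ at the switch then gives $|x-b|^2-|x-o|^2\le O(|\zeta|)$. On the other hand,
\[
|x-b|^2-|x-o|^2\ge1-(x_k-o_k)^2-O(\eta)\ge\min_{l\in\Z}|x_k-l|-O(\eta).
\]
So $x_k$ is within $O(|\zeta|+\eta)$ of an integer. By \eqref{eq:slab}, $x_m$ lies in an interval of length $O(\min(\eta,|\zeta|))$, and $x_i$ lies in one of length $O(\eta)$. The product of the three lengths is $O(\eta^2|\zeta|)$. This proves \eqref{eq:switch} and the claim.

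\smallskip
{\sc Step 3.} By Lemma~\ref{lem:cell}$(b)$, the smooth function $M_a(\zeta)$ satisfies $M_a(0)=w_0$ and $M_a(\zeta)\ge w_0+cs_a^2$. In particular its differential vanishes at $0$. Together with \eqref{eq:main} and Step 2, this gives $(b)$.
\end{proof}

From now on $\rho$ is fixed. Completing the square in Lemma~\ref{lem:local}$(b)$ would lose $O(\eta^4)$ per point. The next lemma shows that the linear terms cost nothing away from the defects.

\begin{lemma}[Telescoping]\label{lem:linear}
Let $\Gamma=\G\cup\B$ be a partition of a periodic set into periodic subsets, where all points of $\G$ are $\rho$-regular. Then, for small $\eta$,
\[
\Big|\sum_{a\in\G}L_a\Big|\le C\eta^{9/4}\Big(|\B|+\sum_{a\in\G}z_a^2\Big).
\]
\end{lemma}

\begin{proof}
{\sc Step 1.} We first work on $\A$. A symmetry permutes the $g_f$, and permutes the $\theta_b$ up to sign. By averaging, we choose the expressions of the $L_a$ in the strain variables compatibly with the symmetries.

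Add the coefficients of a given variable over all $a\in\A$. For $\theta_b$ the total is $0$, because by (P1) some symmetry sends $\theta_b$ to $-\theta_b$. For $g_f$ the total is a number $\sigma_f=O(\eta^3)$, invariant under the symmetries. The dilation $u_b=tb$ has $\theta_b=0$ and $g_f=2t/\eta$. By Lemma~\ref{lem:local}$(a)$ the mean of $E_a$ over a period is then \eqref{eq:dil}. Hence the $\sigma_f$ sum to zero over a period.

For a column site $b$ with axis $e_i$, let $b^\pm=b\pm2e_i$ and
\[
P_b=\{x:\ |x_i-b_i|\le1,\ |x_j-b_j|\le2\text{ for }j\ne i\}.
\]
For fixed $i$ these boxes tile $\R^3$. The contacts normal to $e_i$ which meet $P_b$ are of two kinds. Two of them join $b$ to $b^\pm$ and lie on the boundary of the box; by (P1) they have the same coefficient $\sigma$. The others lie in the plane $x_i=b_i$. For such a contact $f$, let $f^\pm$ be its upper and lower sites, and let $\omega_{bf}$ be the fraction of its area inside $P_b$. The share of $b$ in the formal sum $\sum_f\sigma_fg_f$ is
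\[
\Lambda_b=\frac1\eta\Big[\frac\sigma2\big(u^i_{b^+}-u^i_{b^-}\big)+\sum_f\omega_{bf}\sigma_f\big(u^i_{f^+}-u^i_{f^-}\big)\Big].
\]
All column sites are equivalent and the $\sigma_f$ sum to zero, so $\sigma+\sum_f\omega_{bf}\sigma_f=0$. Put
\[
J_b=\frac1\eta\Big[\frac\sigma2\big(u^i_b+u^i_{b^+}\big)+\sum_f\omega_{bf}\sigma_f\,u^i_{f^+}\Big].
\]
Its coefficients are $O(\eta^2)$ and sum to zero, so $J_b$ depends only on differences of displacements. The reflection in the plane $x_i=b_i-1$ is a symmetry. It exchanges $b$ and $b^-$, and fixes the sites $f^-$. Therefore
\begin{equation}\label{eq:tele}
\Lambda_b=J_b-J_{b^-},\qquad|J_b|+|J_{b^-}|\le C\eta^2z_b,\qquad|\Lambda_b|\le C\eta^3z_b .
\end{equation}

{\sc Step 2.} These expressions are local, so they make sense at the points of $\G$. At most $C|\B|$ points of $\G$ lie within distance $4R_1$ of $\B$. Away from them, each strain variable receives its total coefficient. Hence
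\[
\sum_{a\in\G}L_a=\sum_{b\in\G\text{ of column type}}\Lambda_b+O(\eta^3|\B|).
\]
Modulo the periods, the points of column type in $\G$ split into maximal runs $b,b^+,b^{++},\dots$ A closed run contributes $0$. Every other run ends next to a point of $\B$, so there are at most $C|\B|$ of them.

Let $m=\lceil\eta^{-1/2}\rceil$. A run of length at most $m$ contributes $O(m\eta^3)$. A longer run contributes the difference of two end values of $J$. Compare each end value with the average of $J$ over the $m$ nearest points of the run. By \eqref{eq:tele} it is at most
\[
Cm\eta^3+\frac{C\eta^2}m\sum z_b\le Cm\eta^3+\frac{C\eta^2}{\sqrt m}\Big(1+\sum z_b^2\Big),
\]
where the sums run over these $m$ points. Adding over the runs proves the lemma.
\end{proof}

\begin{prop}[Periodic inequality]\label{prop:periodic}
Let $\eta$ be small. Every non-empty, locally finite, periodic set $\Gamma$ has a periodic partition $\G\cup\B$, with all points of $\G$ $\rho$-regular, such that
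\[
\sum_{a\in\Gamma}(W_a-w)\ge c\eta^2\Big(|\B|+\sum_{a\in\G}s_a^2\Big).
\]
\end{prop}

\begin{proof}
By Lemma~\ref{lem:local} with $u=0$, the mean of $E_a(0)$ over the sites of $\A$ is $w$. So $w=w_0\eta^2+O(\eta^3)$.

\smallskip
{\sc Step 1} ({\em Defects}). Let $R$ be given by Proposition~\ref{prop:compact}$(c)$. Put
\[
\mathcal H=\{b:W_b>(w_0+1/R)\eta^2\},\qquad\mathcal H'=\{b:W_b>\eta\}\subset\mathcal H .
\]
Let $\B$ consist of the points within distance $R$ of $\mathcal H$, and let $\G=\Gamma\setminus\B$. All points of $\G$ are $\rho$-regular. By Proposition~\ref{prop:compact}$(a)$, $|\B|\le C_1|\mathcal H|$.

Apply Proposition~\ref{prop:compact}$(b)$ with $\varepsilon=1/(4RC_1)$. All points of $\B\setminus\mathcal H$ satisfy $W_a\ge(w_0-\varepsilon)\eta^2$, except for at most $C|\mathcal H'|$ of them, which satisfy $W_a\ge0$. For small $\eta$ we obtain
\[
\sum_{a\in\B}(W_a-w_0\eta^2)\ge\frac{\eta^2}{2R}|\mathcal H|+\frac\eta4|\mathcal H'|-\varepsilon\eta^2|\B|-C\eta^2|\mathcal H'|\ge\frac{\eta^2}{4RC_1}|\B| .
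\]
Thus $\sum_{\B}(W_a-w)\ge c\eta^2|\B|$.

\smallskip
{\sc Step 2} ({\em Regular points}). In the sum of Lemma~\ref{lem:local}$(a)$ over $\G$, the terms $X_{ab}$ with both points in $\G$ cancel. So
\[
\sum_\G W_a=\sum_\G E_a+O(\eta^3|\B|).
\]
Let $n'$ and $n''$ be the numbers of points of isolated and of column type in $\G$. Counting the contacts between the two types by (P2) gives
\begin{equation}\label{eq:count}
12n'-4n''=O(|\B|).
\end{equation}
The two values of $E_a(0)-w$ are $O(\eta^3)$, and their mean with weights $\frac14,\frac34$ is zero. Hence $\sum_\G(E_a(0)-w)=O(\eta^3|\B|)$. Moreover
\[
\sum_\G z_a^2\le C\sum_\G s_a^2+C|\B| .
\]
Lemmas~\ref{lem:local}$(b)$ and~\ref{lem:linear} now give
\[
\sum_{a\in\G}(W_a-w)\ge\big(c\eta^2-C\eta^{9/4}\big)\sum_{a\in\G}s_a^2-C\eta^{9/4}|\B| .
\]
Adding Step 1 completes the proof.
\end{proof}

\noindent{\sc Proof of Theorem~\ref{thm:main}.}
Projecting a point coordinatewise onto $[0,1]^3$ does not increase its distance to any point of the cube. So it suffices to consider grids in the cube.

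Let $\Gamma_n\subset[0,1]^3$ have at most $n$ points. Put $L=2n^{1/3}$ and $\Gamma=L\Gamma_n+L\Z^3$. Periodization does not increase distances, so \eqref{eq:sum} and Proposition~\ref{prop:periodic} yield
\begin{equation}\label{eq:final}
8n\Big(L^p\norm{\dist(U,\Gamma_n)}_{L^p}^p-D\Big)\ge8(\lambda-D)\big(n-|\Gamma|\big)+c\eta^2\Big(|\B|+\sum_{a\in\G}s_a^2\Big)\ge0 .
\end{equation}

\noindent$(a)$ By \eqref{eq:final}, $n^{1/3}e_{n,p}(U)\ge\frac12D^{1/p}$ for every $n$. Conversely, $L^3/8+O(L^2)$ Voronoi cells of $\A$ meet $[0,L]^3$, and the mean of $\dist(x,\A)^p$ over this cube tends to $D$ as $L\to\infty$. Theorem~\ref{thm:zador} gives $(a)$.

\smallskip
\noindent$(b)$ Now $\eta$ is fixed and the left side of \eqref{eq:final} is $o(n)$. So $n-|\Gamma|$, $|\B|$ and $\sum_\G s_a^2$ are $o(n)$. Fix $R'$ and $\varepsilon'>0$. The points of $\G$ are separated, so only $o(n)$ of them lie within distance $R'$ of $\partial[0,L]^3$, of $\B$, or of a point with $s_a>\varepsilon'$.

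At any other point, all strain variables within distance $R'-10$ are at most $\varepsilon'$. They control the differences of displacements, by Section~\ref{sec:strain}. Hence $L\Gamma_n$ is $(R,\varepsilon)$-crystalline there, if $R'$ is large and then $\varepsilon'$ is small. The proportion of the types follows from \eqref{eq:count}.

\smallskip
\noindent$(c)$ By Proposition~\ref{prop:vol}, for small $\eta$ the cells of $\A$ have volumes $8t'$ and $8t''$, with $t'<1<t''$ and $\frac14t'+\frac34t''=1$. The partition of $[0,L]^3$ by these cells has entropy $\log(L^3/8)-\gamma+o(1)$, where
\[
\gamma=\tfrac14t'\log t'+\tfrac34t''\log t''>0 .
\]
So $\Qent\le e^{-\gamma/3}\Qvq<\Qvq$.

Suppose that $\Qeq=\Qvq$. A diagonal argument gives asymptotically optimal partitions $(A_i,x_i)_{i\le n}$ with asymptotically equal volumes, and we may take $x_i\in[0,1]^3$. The grids $\{x_i\}$ then satisfy $(b)$. After dilation by $L=2n^{1/3}$,
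\[
\sum_i\int_{A_i}\big(\norm{x-x_i}^p-\min_j\norm{x-x_j}^p\big)dx=o(n).
\]
By $(b)$, the cells of crystalline points fill all but $o(n)$ of the volume. The cell boundaries of $\A$ are null sets. So for each $\varepsilon>0$ there is $\delta>0$ such that, outside a set of volume $\varepsilon n+o(n)$, every point $x_j$ other than the nearest costs at least $\delta$ more.

It follows that the partition agrees with the Voronoi partition up to a volume $o(n)$. Hence all but $o(n)$ Voronoi cells have volume $8+o(1)$. But by $(b)$ a quarter of them have volume $8t'+o(1)$, a contradiction.\qed

\section{Concluding remarks and prospects}

Theorem~\ref{thm:main} identifies the optimal Voronoi grids for these norms, and so gives access to their dual error, which was asked for in \cite{PW}. Let $F_p(x;\Gamma)^p$ be the infimum of $\int\norm{x-a}^p\mu(da)$ over the probability measures $\mu$ on $\Gamma$ with barycentre $x$. This is the local dual quantization error of \cite{PW}. For $p>1$ and grids $\Gamma_n$ as in Theorem~\ref{thm:main}$(b)$,
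\[
2n^{1/3}F_p(U;\Gamma_n)\longrightarrow F_p(4U;\A)\quad\text{in distribution.}
\]
Indeed, by $(b)$ the dilated grid seen from $2n^{1/3}U$ converges locally, in distribution, to $\A-4U$. It remains to see that $F_p(0;\cdot)$ is continuous under local convergence to a translate of $\A$. It is upper semicontinuous: truncate a nearly optimal $\mu$, move its atoms, and correct its barycentre with a small mass on a surrounding simplex. It is lower semicontinuous because a bound on the $p$-th moment, $p>1$, preserves the barycentre under weak limits.

Several questions remain. The threshold $\eta_0$ comes from a compactness argument and is not explicit. As $\eta\to\infty$ the norm becomes Euclidean up to scaling, and there A15 is no longer optimal for $p=2$ \cite{KN}. So the ground state must change along this family, and it would be interesting to know where. Gersho's conjecture for the Euclidean norm remains open, but a proof of it cannot rest only on properties shared by all smooth, strictly convex norms. We have not determined the dual quantization constant of these norms, nor whether optimal dual grids crystallize.

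\appendix
\section{The volumes of the two cells}

We prove Proposition~\ref{prop:vol}. It suffices to treat $V_0$, because the volumes of two isolated cells and six column cells add up to $64$.

Let $f=K_0\cap K_b$ be normal to $e_i$. Outside an $O(\eta)$-neighbourhood of the edges of $f$, the boundary between $V_0$ and $V_b$ is given by
\[
x_i^2+\eta|x|^2=(x_i-b_i)^2+\eta|x-b|^2 .
\]
This is a plane through the centre $b/2$ of $f$. So the signed volume between this plane and $f$, taken over the whole of $f$, is zero. Thus $\vol(V_0)-8$ is the sum of the corrections to this planar model along the edges of the contacts. The neighbourhoods of their endpoints contribute $O(\eta^3)$.

Consider a section normal to such an edge, through a point $x$ of the edge. Three cubes meet at $x$. In local coordinates $(\xi,\upsilon)$ centred at $x$ they are
\[
K_b=\{\xi\le0,\upsilon\le0\},\qquad K_{b'}=\{\xi\ge0,\upsilon\le0\},\qquad K_o=\{\upsilon\ge0\}.
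\]
Put
\[
h=\tfrac\eta4\big(|x-b|^2-|x-o|^2\big),\qquad h'=\tfrac\eta4\big(|x-b'|^2-|x-o|^2\big).
\]
Both numbers are non-negative. At distance $O(\eta)$ from $x$, up to a common constant and errors $O(\eta^2)$, the halved squared distances to $b,b',o$ are
\[
\max(\xi,\upsilon)+2h,\qquad\max(-\xi,\upsilon)+2h',\qquad-\upsilon .
\]
Up to an area $O(\eta^3)$, the cell of $b$ is therefore
\[
\{\xi<h'-h,\quad\upsilon<-h,\quad\xi+\upsilon<-2h\}.
\]
This is a shifted quadrant from which a right triangle with legs $h'$ has been removed. Its area correction to the planar model is $-h(h'-h)-h'^2/2$. The correction for $b'$ is symmetric, and the three corrections sum to zero. So when $h=h'$ the correction for $o$ is $h^2$.

By (P2), the edges of the contacts of $K_0$ are its twelve edges and one midline of each of its six faces.

\smallskip
-- On the edge $\{(1,1,t):|t|\le1\}$ we have $b=0$, $b'=(0,2,\pm1)$ and $o=(2,1,0)$. So $h=\eta/4$ and $h'=\eta(1-|t|)/2$, and the edge contributes
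\[
-\frac{\eta^2}{16}\int_{-1}^1\big[(1-2|t|)+2(1-|t|)^2\big]dt=-\frac{\eta^2}{12}.
\]

-- On the midline $\{(1,0,t):|t|\le1\}$ we have $o=0$ and $b,b'=(2,\pm1,0)$. So $h=h'=\eta/4$, and the midline contributes $\eta^2/8$.

\smallskip
By (P1) the other edges and midlines contribute the same amounts. Hence
\[
\vol(V_0)=8-\eta^2+\tfrac34\eta^2+O(\eta^3)=8-\tfrac14\eta^2+O(\eta^3).\qquad\Box
\]

\end{document}
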